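\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\Upsilon}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\title[The limit law of self-intersection counts]{The limit law and a local limit theorem for self-intersection counts of geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N(T)$ count the self-intersections of a random geodesic segment of length $T$ on a closed, negatively curved surface. Lalley proved that $(N(T)-\kappa T^2)/T$ has a limit law, but did not identify it. We show that the limit is a Gaussian quadratic form whose operator inverts the wave operator on the space of geodesics. It is never degenerate and never Gaussian. Convergence holds at a polynomial rate and for all moments. In curvature $-1$ we compute the law: its coefficients are multiples of the reciprocal Laplace and Casimir eigenvalues, and its Laplace transform has a closed expression in the Selberg zeta function. For these surfaces we also prove a local limit theorem, which gives the asymptotic number of closed geodesics of length at most $L$ with exactly $n$ self-intersections when $n=\kappa L^2+O(L)$.
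\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Self-intersections of random geodesics}
Let $\U$ be a closed, connected, oriented surface of negative curvature and area $A$. Draw a unit tangent vector $v$ from the normalized Liouville measure $\mu$. Let $N(T)$ be the number of pairs of times $s<t$ in $[0,T]$ at which the geodesic determined by $v$ crosses itself transversally, and put\footnote{This value of $\kappa$ is forced by Crofton's formula \eqref{crofton}. The arXiv version of \cite{Lal} prints a different normalization.}
\[
\kappa=\frac1{\pi A},\qquad W_T=\frac{N(T)-\kappa T^2}{T}.
\]
Lalley \cite{Lal} proved that $W_T$ converges in distribution. He obtained the limit as a weak limit of Gaussian quadratic forms, expected it to be non-Gaussian, and saw no way to identify it. Chas and Lalley \cite{CL} point out that the limit theorem does not even exclude a point mass, in which case the fluctuations would be of smaller order than $T$. Our first two theorems settle these questions.

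\begin{theorem}\label{thm:random}
Let $\alpha_1,\alpha_2,\dots$ be the nonzero eigenvalues of the Hilbert--Schmidt operator $Q$ defined by \eqref{Q}. Infinitely many of them are positive and infinitely many are negative. There are constants $\alpha_0\in\R$ and $c>0$ such that, if $Z_j$ are independent standard Gaussians and
\begin{equation}\label{Psi}
\Psi=\alpha_0+\sum_{j\ge1}\alpha_j(Z_j^2-1),
\end{equation}
then
\[
\sup_x|P(W_T\le x)-P(\Psi\le x)|=O(T^{-c}),
\]
and every moment of $W_T$ converges to that of $\Psi$. The law of $\Psi$ is not Gaussian, and it has a smooth, everywhere positive density $\varrho$.
\end{theorem}

Suppose now that $\U$ has curvature $-1$ and genus $g$, so that $\kappa=1/(4\pi^2(g-1))$. Let $0<\lambda_1\le\lambda_2\le\cdots$ be the nonzero Laplace eigenvalues. Let
\[
\cZ(s)=\prod_\gamma\prod_{k\ge0}(1-e^{-(s+k)\ell(\gamma)})
\]
be the Selberg zeta function, where $\gamma$ runs over the primitive oriented closed geodesics. The Euler--Selberg constant $b_\U$ is defined by $\cZ'(s)/\cZ(s)=(s-1)^{-1}+b_\U+o(1)$ as $s\to1$.

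\begin{theorem}\label{thm:explicit}
In curvature $-1$, the variable $\Psi$ has the law of
\begin{equation}\label{explicit}
2\kappa\Bigg(b_\U-1+\sum_{j\ge1}\frac{Z_j^2-1}{\lambda_j}-\sum_{n=2,4,6,\dots}\frac{\chi_n^2-d_n}{n(n-1)}\Bigg),\qquad d_n=(2n-1)(2g-2),
\end{equation}
where $\chi_n^2$ is chi-squared with $d_n$ degrees of freedom and all variables are independent. For $1<s<2$,
\begin{equation}\label{zeta}
E\exp\Big(\frac{s(1-s)}{4\kappa}\Psi\Big)=\Big(\frac{s(s-1)\cZ'(1)}{\cZ(s)}\Big)^{1/2}\exp\Big(-\frac{\pi(g-1)}2\int_1^s(2x-1)\cot\frac{\pi x}2\,dx\Big).
\end{equation}
Two hyperbolic surfaces have the same limit law if and only if they are isospectral.
\end{theorem}

In particular, $\Var N(T)\sim8\kappa^2\big(\sum_j\lambda_j^{-2}+\pi^2(g-1)/6\big)T^2$.

\subsection{Self-intersections of closed geodesics}
Let $N(\gamma)$ be the number of self-intersections of a primitive closed geodesic $\gamma$. In curvature $-1$, it is also shown in \cite{Lal} that $(N(\gamma)-\kappa L^2)/L$ has a limit law when $\gamma$ is uniform among the closed geodesics of length $\le L$. A weak limit only counts geodesics whose self-intersection number lies in a window of width comparable to $L$. The next theorem counts those with one prescribed value.

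\begin{theorem}\label{thm:local}
Let $\U$ have curvature $-1$, let $\varrho$ be the density of \eqref{explicit}, and put
\[
\varrho^*(y)=\int_0^\infty\varrho(y+2\kappa s)e^{-s}\,ds.
\]
There is $c>0$ such that, uniformly in $n$, the number of primitive oriented closed geodesics of length $\le L$ with exactly $n$ self-intersections is
\[
\frac{e^L}{L^2}\Big(\varrho^*\Big(\frac{n-\kappa L^2}L\Big)+O(L^{-c})\Big).
\]
\end{theorem}

Since $\varrho^*>0$, this is an asymptotic formula whenever $n=\kappa L^2+O(L)$. It also identifies the weak limit for closed geodesics: it is the law of $\Psi-2\kappa\mathcal E$, with $\mathcal E$ an independent standard exponential variable.

Earlier counts concern other regimes. For fixed $n$ the growth in $L$ is polynomial \cite{Mir,ES}. Parlier \cite{Par} and Torkaman \cite{Tor} bound the number of geodesics with few self-intersections relative to $L^2$. Sampling by word length gives Gaussian fluctuations of order $L^{3/2}$ \cite{CL,Wro}, and so does uniform sampling of closed geodesics in variable curvature \cite{Lal}. We prove no local theorem in those cases. In variable curvature we characterize the $\alpha_j$ but have no closed formula for them.

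The representation of $N(T)$ as a degenerate $U$-statistic, and the method of bounding its moments by counting gaps, come from \cite{Lal}. Rather than diagonalizing the kernel in $L^2(\mu)$, as the heuristic argument there does, we work in the Hilbert space given by the asymptotic covariance, a form studied by Guillarmou \cite{Gui}. There Bonahon's intersection form \cite{Bon} inverts a wave operator. This is an infinitesimal version of Otal's recovery of a current from its intersection numbers \cite{Ota}. In curvature $-1$ that wave operator is familiar from integral geometry; see \cite{Cz}. The local theorem uses Weyl differencing, as in the study of quadratic forms \cite{BG}, and a four-point difference modelled on the temporal distance function of \cite{Dol}. These arguments cannot detect parity, which we treat with a theorem of Johnson \cite{Joh}.

\medskip\noindent\textbf{Standing notation.} The geodesic flow on $S\U$ is $\phi_t$, and $\iota u=-u$. The deck group of the universal cover $\tilde\U$ is $\Gamma$, and $\tilde v(t)$ is a lift of the geodesic determined by $v$. The positive constants $c,C$ may change from line to line. We fix $\delta<1/2$ smaller than a twentieth of the injectivity radius. A quantity is \emph{negligible} if it is $O(T^{-B})$ for every $B$.

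\section{The intersection kernel}

\subsection{Mixing and close returns}
Fix $o\in\tilde\U$ on no lift of a closed geodesic, and identify the circle at infinity with the unit circle at $o$. The space $\cG$ of oriented geodesics consists of the pairs $(x,y)$ of distinct past and future endpoints. The weak stable and unstable foliations are $C^{1+\alpha}$ for some $\alpha>0$ \cite{HK}. Hence so are $x$ and $y$, as functions on $S\tilde\U$. The Liouville volume, of total mass $2\pi A=2/\kappa$ on $S\U$, therefore has the form $\omega(x,y)\,dx\,dy\,dt$, with $\omega$ positive and locally H\"older.

By \cite{Dol,Liv}, H\"older functions on $S\U$, or on a finite connected cover of $S\U$, satisfy
\begin{equation}\label{mix}
|\Cov(f,f'\circ\phi_t)|\le Ce^{-c|t|}\|f\|_{C^\alpha}\|f'\|_{C^\alpha}.
\end{equation}
Let $\|F\|_u$ be the sup norm of $F$ plus its Lipschitz constant along weak unstable leaves. Define $\|F\|_s$ in the same way with weak stable leaves. The next lemma also holds on finite connected covers.

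\begin{lemma}\label{lem:mix}
For $t\ge0$ we have $|\Cov(F,G\circ\phi_t)|\le Ce^{-ct}\|F\|_u\|G\|_s$.
\end{lemma}

\begin{proof}
We may assume that $F$ is supported in a small chart $(x,y,s)$, where $s$ is the Busemann parameter. The strong stable plaques are then the lines on which $(y,s)$ is constant. With a bump function $\chi$, put $F'=\chi(x)\int F\omega\,dx\big/\int\chi\omega\,dx$. This function has H\"older norm $O(\|F\|_u)$. The difference $F-F'$ has mean zero on each plaque, while $G\circ\phi_t$ oscillates there by $O(e^{-ct}\|G\|_s)$. So we may replace $F$ by $F'$. Do the same for $G$, using unstable plaques, and apply \eqref{mix}.
\end{proof}

The lemma applies when $F$ is a smooth function of observations at past times and $G$ is a smooth function of observations at future times.

\begin{lemma}\label{lem:return}
For every time $s$ and interval $I$,
\[
P\big(\dist(\eta\tilde v(s),\tilde v(I))\le\eps\text{ for some }\eta\in\Gamma\setminus\{1\}\big)\le C\eps(1+|I|).
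\]
\end{lemma}

\begin{proof}
We may take $s=0$, $|I|\le1$ and $\eps<\delta$. Condition on $z=\tilde v(0)$, and consider the points $\eta z$ whose distance from $z$ is within $\eps$ of $|t|$ for some $t\in I$. Let $J_\eta$ be the length at $\eta z$ of the Jacobi field which vanishes at $z$ with unit derivative. Two rays from $z$ that end within bounded distance of each other are exponentially close before that. By the Riccati equation, their Jacobi fields have comparable lengths. Hence the directions passing within $\eps$ of $\eta z$ have measure $O(\eps/J_\eta)$, and those passing within $\delta$ have measure at least $c/J_\eta$. The latter sets have bounded overlap, so $\sum1/J_\eta\le C$.
\end{proof}

\subsection{Smoothing the kernel}
For $0<a,b\le\delta$, let $H(u,u')$ be the indicator that the segments of lengths $a,b$ issuing from $u,u'$ cross transversally. Crofton's formula gives, for every $u$ and $u'$,
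\begin{equation}\label{crofton}
\int H(u,\cdot)\,d\mu=\int H(\cdot,u')\,d\mu=\frac{ab}{2\pi A}\int_0^{2\pi}|\sin\theta|\,d\theta=2\kappa ab.
\end{equation}
The kernel is locally constant off the closed set $\Sigma$ where an endpoint of one segment lies on the other. Choose smooth cutoffs $0\le\chi_m\le1$, symmetric if $a=b$, with $C^k$ norms $O(2^{km})$, which vanish within $2^{-m}$ of $\Sigma$ and equal $1$ beyond distance $2^{2-m}$. Put $H_m=\chi_mH$ for $m\ge1$, and $H_0=0$. Then
\begin{equation}\label{Hm}
\sup_tP\big(H_m(v,\phi_tv)\ne H(v,\phi_tv)\big)\le C2^{-m}.
\end{equation}
Indeed, both kernels vanish when $|t|\le5\delta$, and Lemma~\ref{lem:return} applies otherwise.

Call a kernel \emph{centered} if its integral in either variable vanishes. Let $D_m$ be the centered kernel obtained from $H_m-H_{m-1}$ by subtracting its two partial integrals and adding its mean. The $D_m$ are uniformly bounded. The sections of the $\eps$-neighbourhood of $\Sigma$ have measure $O(\eps)$, so
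\begin{equation}\label{Dm}
\sup_u\int|D_m(u,\cdot)|\,d\mu+\sup_tE|D_m(v,\phi_tv)|\le C2^{-m}.
\end{equation}
For each $t$, almost surely $\sum_mD_m=H-2\kappa ab$ at $(v,\phi_tv)$.

Let $e_i$ be a real orthogonal basis of nonconstant Laplace eigenfunctions on $S\U$, scaled to have $C^1$ norm $1$. A smooth centered kernel has an expansion $k=\sum c_{ij}e_i\otimes e_j$. The quantity $[k]:=\sum|c_{ij}|$ is bounded by a fixed $C^r$ norm of $k$. Thus $[D_m]\le C2^{Cm}$.

\subsection{Moments}
\begin{lemma}\label{lem:moment}
Let $\nu,\nu'$ be measures on intervals $I,J$ which give mass $O(1)$ to every unit interval. For even $p$,
\[
\Big\|\iint D_m(\phi_sv,\phi_tv)\,d\nu(s)\,d\nu'(t)\Big\|_p\le C_p2^{-m/2p}\sqrt{(1+|I|)(1+|J|)}.
\]
\end{lemma}

\begin{proof}
The $p$th power is an integral over $2p$ times. Let $\Delta$ be the largest distance from one of these times to its nearest neighbour. The expectation of the integrand is $O(2^{-m})$ by \eqref{Dm}. It is also $O(2^{Cm}e^{-c\Delta})$: expand each factor in the $e_i$, and apply Lemma~\ref{lem:mix} on both sides of the isolated time.

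Suppose $|I|\le|J|$. If $\Delta\le R$, with $R\ge1$, the times fall into at most $p$ clusters, each of diameter $O(R)$ and with at least two members. At most $p/2$ clusters contain no time from the $\nu$-variables. Such tuples therefore have measure $O\big(R^{2p}((1+|I|)(1+|J|))^{p/2}\big)$. Finally, $\sum_{R\ge1}R^{2p}\min(2^{-m},2^{Cm}e^{-cR})=O(2^{-m/2})$.
\end{proof}

Let $Y(I,J)$ be the number of crossings $(s,t)\in I\times J$, minus $2\kappa|I||J|$. Cut each interval into as few equal pieces of length $\le\delta$ as possible, and sum Lemma~\ref{lem:moment} over $m$. This gives
\begin{equation}\label{Y}
\|Y(I,J)\|_p\le C_p\sqrt{(1+|I|)(1+|J|)}.
\end{equation}
As $W_T=Y([0,T],[0,T])/2T$, all moments of $W_T$ are bounded for $T\ge1$.

From now on take $a=b=\delta$, and put $K=\delta^{-2}H$, $k_m=\delta^{-2}D_m$ and
\[
U_T(k)=\frac1{2T}\int_0^T\!\!\int_0^Tk(\phi_sv,\phi_tv)\,ds\,dt.
\]
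The variable $2T\,U_T(K-2\kappa)$ is the average of $Y([s,s+T],[t,t+T])$ over $s,t\in[0,\delta]$. By \eqref{Y} and Lemma~\ref{lem:moment},
\begin{equation}\label{approx}
\Big\|W_T-\sum_mU_T(k_m)\Big\|_2\le CT^{-1/2},\qquad\|U_T(k_m)\|_2\le C2^{-m/4}.
\end{equation}

\section{$U$-statistics}

For real H\"older functions on $S\U$, put
\[
\langle f,f'\rangle=\int_\R\Cov(f,f'\circ\phi_t)\,dt.
\]
This form is nonnegative, and it vanishes on constants and coboundaries. Let $\cH$ be the Hilbert space obtained by factoring out null vectors and completing. Let $\mathbb G(f)$, $f\in\cH$, be the centered Gaussian process with covariance $\langle\cdot,\cdot\rangle$. For a smooth, symmetric, centered kernel $k=\sum c_{ij}e_i\otimes e_j$, put
\[
U(k)=\tfrac12\sum c_{ij}\mathbb G(e_i)\mathbb G(e_j),\qquad Q_kf=\tfrac12\sum c_{ij}\langle e_j,f\rangle e_i.
\]
The operator $Q_k$ is self-adjoint and of trace class. We have $EU(k)=\operatorname{tr}Q_k$ and $\Var U(k)=2\|Q_k\|_{HS}^2$.

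\begin{lemma}\label{lem:lindeberg}
$|Ee^{i\xi U_T(k)}-Ee^{i\xi U(k)}|\le C(1+|\xi|[k])^3T^{-c}$.
\end{lemma}

\begin{proof}
We use Lindeberg's method. We may assume that the expansion of $k$ is finite, since no constant will depend on its length. Write $e^{i\xi U_T(k)}=F(S)$, where $S_j=T^{-1/2}\int_0^Te_j(\phi_tv)\,dt$ and $F(z)=\exp(\frac{i\xi}2\sum c_{jl}z_jz_l)$. Cut $[0,T]$ into blocks of length $T^{1/5}$, separated by gaps of length $\log^2T$. Deleting the gaps and the incomplete last block changes each $S_j$ by $O(T^{-1/11})$ in $L^2$.

Starting from the last block, replace each block's contribution $X$ to $S$ by an independent centered Gaussian vector with covariances $T^{-4/5}\langle e_j,e_l\rangle$. At each step expand $F$ to second order in $X$. The Taylor coefficients depend only on earlier blocks and on the Gaussians. By Lemma~\ref{lem:mix}, they decouple from $X$ up to a negligible multiple of $(1+|\xi|[k])^3$. The covariances of $X$ and of its replacement differ by $O(1/T)$.

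The coordinates of $X$ are $O(T^{-3/10})$. Those of all the partial sums are bounded in $L^4$, by the counting argument of Lemma~\ref{lem:moment}. So the Taylor remainder has expectation $O((1+|\xi|[k])^3T^{-9/10})$. There are at most $T^{4/5}$ blocks. The final Gaussian vector has the law of $(1+O(T^{-1/6}))(\mathbb G(e_j))_j$, and the lemma follows.
\end{proof}

By \eqref{approx} and Fatou's lemma, $\|U(k_m)\|_2\le C2^{-m/4}$. Therefore $\Psi=\sum_mU(k_m)$ converges in $L^2$, and $Q=\sum_mQ_{k_m}$ converges in Hilbert--Schmidt norm. The spectral theorem gives \eqref{Psi}, with $\alpha_0=\sum_m\operatorname{tr}Q_{k_m}$. Apply Lemma~\ref{lem:lindeberg} to $k_1+\dots+k_m$, with $2^m$ a small power of $T$. We obtain
\begin{equation}\label{rate}
|Ee^{i\xi W_T}-Ee^{i\xi\Psi}|\le C(1+|\xi|)^3T^{-c}.
\end{equation}

For a H\"older function $f$ of mean zero, $Qf$ is represented by the function
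\begin{equation}\label{Q}
Qf(u)=\frac12\int_\R\Big(\int K(u,u')f(\phi_su')\,d\mu(u')\Big)ds.
\end{equation}
Indeed, the same formula with $k_m$ in place of $K$ represents $Q_{k_m}f$. By \eqref{mix} and \eqref{Dm}, its inner integral is $O(\min(2^{-m},2^{Cm}e^{-c|s|}))$. So $Q_{k_m}f$ has sup norm $O(m2^{-m})$ and $C^1$ norm $O(2^{Cm})$. Hence \eqref{Q} converges uniformly, and by interpolation it defines a H\"older function.

Composition with $\iota$ is an isometric involution of $\cH$. Let $\cH_+$ be its fixed space. Since $K(u,\iota u')=K(u,\phi_{-\delta}u')$, the operator $Q$ vanishes on $\cH_+^\perp$.

\section{The wave operator and the proof of Theorem~\ref{thm:random}}

\subsection{The inverse of $Q$}
Let $F$ be a compactly supported H\"older function on $\cG$. Choose a compactly supported H\"older function $\hat F$ on $S\tilde\U$ whose integrals along geodesics give $F$. Put $\mathsf PF=\sum_{\eta\in\Gamma}\hat F\circ\eta$, a function on $S\U$. Its integral over a primitive closed geodesic $\gamma$ is $\sum F(\tilde\gamma)$, summed over the oriented lifts of $\gamma$. By Liv\v sic's theorem, a H\"older function whose integrals over all closed geodesics vanish is a coboundary. So the class of $\mathsf PF$ in $\cH$ does not depend on $\hat F$. By a partition of unity, every H\"older function on $S\U$ arises in this way.

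Define the \emph{wave operator} by
\[
\Omega\Phi=2\omega^{-1}\partial_x\partial_y\Phi,\qquad\Phi\in C_c^\infty(\cG).
\]

\begin{proposition}\label{prop:green}
In $\cH$ we have $Q\,\mathsf P(\Omega\Phi)=\kappa\,\mathsf P(\Phi+\Phi\circ\iota)$.
\end{proposition}

\begin{proof}
Put $F=\Omega\Phi$ and $f=\mathsf PF$. Then $f$ has mean zero. By Liv\v sic's theorem it suffices to find a constant $b$ such that, for every primitive closed geodesic $\gamma$,
\begin{equation}\label{periods}
\int_\gamma Qf=\kappa\sum_{\tilde\gamma}\big(\Phi(\tilde\gamma)+\Phi(\iota\tilde\gamma)\big)+b\,\ell(\gamma).
\end{equation}
Let $n(u;s,t)$ count the crossings with $\gamma$ of the geodesic determined by $u$, during the time interval $[s,t]$. Unfolding \eqref{Q} gives
\[
\int_\gamma Qf=\frac\kappa4\lim_{R\to\infty}\frac1\delta\int_0^\delta\!\int\hat F(u)\,n(u;a-R,a+R)\,d\mathrm{vol}(u)\,da.
\]
We may also average over $R$ in a unit interval, and we do so.

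Let $x_R,y_R$ be the points at distance $R$ from $o$ on the rays to $x,y$. The geodesic determined by $u\in\operatorname{supp}\hat F$ passes within $O(e^{-cR})$ of these points at times $-R+\tau_-(u)$ and $R+\tau_+(u)$. Here $\tau_\pm$ are continuous and independent of $R$, being given by Busemann functions. Replace the window $[a-R,a+R]$ by $[-R+\tau_-,R+\tau_+]$. By mixing and \eqref{crofton}, this changes the limit of the inner integral by $2\kappa\ell(\gamma)\int\hat F\,(\tau_+-\tau_-)$. To see this, approximate $\tau_\pm$ by step functions. This change accounts for the term $b\,\ell(\gamma)$.

Let $d(z,z')$ be the number of lifts of $\gamma$ that separate $z$ from $z'$. The new crossing count is $d(x_R,y_R)$, unless an end of the window lies within $O(e^{-cR})$ of a lift of $\gamma$. After averaging over $R$, that event has measure $o(1)$, and the error on it is bounded. It remains to evaluate
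\[
\frac\kappa2\lim_R\iint\Phi_{xy}\,d(x_R,y_R)\,dx\,dy.
\]
Write $d(x_R,y_R)=d(o,x_R)+d(o,y_R)-2e_R(x,y)$, where $e_R$ counts the lifts separating $o$ from both points. The first two terms contribute nothing, since each depends on one variable only. A lift counted by $e_R$ separates $o$ from the segment $[x_R,y_R]$, so only finitely many lifts occur on $\operatorname{supp}\Phi$. In the limit, $\tilde\gamma$ is counted when both $x$ and $y$ lie in the arc $J$ that it cuts off from $o$. As $\Phi$ vanishes near the diagonal,
\[
\iint_{J\times J}\Phi_{xy}\,dx\,dy=-\Phi(\tilde\gamma)-\Phi(\iota\tilde\gamma).
\]
This proves \eqref{periods}.
\end{proof}

The vectors $\mathsf P\Phi$ are dense in $\cH$. So $Q$ is injective on $\cH_+$, and $2\kappa Q^{-1}$ is a self-adjoint realization of $\Omega$ on that space.

\subsection{The signs of the eigenvalues}
\begin{lemma}\label{lem:signs}
The operator $Q$ has infinitely many eigenvalues of each sign.
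\end{lemma}

\begin{proof}
Let $\Phi$ range over the unit ball of a finite-dimensional subspace of $C_c^\infty(\R^2)$. Put $\Phi_\eps(x,y)=\Phi((x-x_0)/\eps,(y-y_0)/\eps)$. Lift $\Phi_\eps$ and $\Omega\Phi_\eps$ to a flow box $B$ of length $\delta$ and cross-section $O(\eps)\times O(\eps)$. The lifts have sizes $O(1)$ and $O(\eps^{-2})$, and H\"older norms $O(\eps^{-C})$. By Proposition~\ref{prop:green},
\[
\langle Q\mathsf P\Omega\Phi_\eps,\mathsf P\Omega\Phi_\eps\rangle=\kappa\langle\mathsf P(\Phi_\eps+\Phi_\eps\circ\iota),\mathsf P\Omega\Phi_\eps\rangle.
\]
By \eqref{mix}, the times $|t|>R:=C'\log(1/\eps)$ contribute $o(1)$ to the right side, if $C'$ is large. Unfold the remaining integral as a sum over $\Gamma$. The identity element contributes $\kappa^2\iint\Phi\Phi_{xy}$.

The other elements contribute $O(\eps^{-2}R\,\mu(B\cap\mathcal R))$. Here $\mathcal R$ is the event of Lemma~\ref{lem:return}, with $s=0$, $I=[-R-1,R+1]$ and distance $C\eps$. Since $\mu(\mathcal R)=O(\eps R)$, averaging over $(x_0,y_0)$ in a fixed small disk gives a centre for which $\mu(B\cap\mathcal R)=O(\eps^3R)$. With such centres the quadratic form tends to $\kappa^2\iint\Phi\Phi_{xy}$. By Plancherel's theorem, this limit has positive definite and negative definite subspaces of every finite dimension.
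\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
By Lemma~\ref{lem:signs}, $|Ee^{i\xi\Psi}|=\prod_j(1+4\alpha_j^2\xi^2)^{-1/4}$ decays faster than any power of $\xi$. The same holds uniformly in a strip about the real axis. So $\Psi$ has a density $\varrho$ in the Schwartz class. It is positive, because $\alpha_iZ_i^2+\alpha_jZ_j^2$ has positive density when $\alpha_i\alpha_j<0$. The fourth cumulant $48\sum\alpha_j^4$ is nonzero, so $\Psi$ is not Gaussian.

The left side of \eqref{rate} is also $O(|\xi|)$, since first moments are bounded. Esseen's smoothing inequality now gives the rate of convergence. The moments converge by \eqref{Y}.
\end{proof}

\section{Proof of Theorem~\ref{thm:explicit}}

In the rest of the paper the curvature is $-1$. Thus $S\U=\Gamma\backslash G$ with $G=\mathrm{PSL}_2(\R)$, and $\phi_t$ is right multiplication by $a_t=\operatorname{diag}(e^{t/2},e^{-t/2})$.

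\subsection{The eigenvalues}
In upper half-plane coordinates $\omega=2/(x-y)^2$, so $\Omega=(x-y)^2\partial_x\partial_y$. This is the Casimir operator of $G$, normalized to act as the positive Laplacian on functions on $\U$. It commutes with translations, and hence with periodization and with integration along geodesics. Proposition~\ref{prop:green} therefore shows that
\begin{equation}\label{eigen}
Qf=\frac{2\kappa}\lambda f\quad\text{if $f$ is smooth, $f\circ\iota=f$, and $\Omega f=\lambda f$ with $\lambda\ne0$}.
\end{equation}

We recall the decomposition of the complex space $L^2(\Gamma\backslash G)$, modulo constants, into irreducible representations \cite{GGP,GK}. Each summand has an orthonormal basis $(f_k)$, where $f_k$ has frequency $k$ in the fibre angle, so that $f_k\circ\iota=(-1)^kf_k$.
\begin{itemize}
\item For each $\lambda_j$ there is one summand with $\Omega=\lambda_j$ and frequencies $k\in\Z$.
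\item For each $n\ge1$ there are summands with $\Omega=n(1-n)$ and frequencies $k\ge n$, together with their complex conjugates. For $n\ge2$ there are $(2n-1)(g-1)$ of each kind.
\end{itemize}
On a summand with $\Omega=\lambda$, the generator of the flow is $X=X_++X_-$, where $X_\pm f_k$ is a multiple of $f_{k\pm1}$ and
\begin{equation}\label{ladder}
4\|X_\pm f_k\|_{L^2}^2=\lambda+k(k\pm1).
\end{equation}

Distinct summands are orthogonal in $\cH\otimes\mathbb C$, and the $f_k$ span a dense subspace. The vectors $Xf_k$ are null. Using these relations for odd $k$, we see that a summand of the first type contributes to $\cH_+\otimes\mathbb C$ only the span of $f_0$. A summand of the second type contributes the span of $f_n$ if $n$ is even. It contributes nothing if $n$ is odd, because then $Xf_n$ is a nonzero multiple of $f_{n+1}$.

None of these spanning vectors is null. Suppose that one of them, $f$, were null. By \eqref{mix}, the integrals $\int_0^Tf\circ\phi_t\,dt$ would be bounded in $L^2$. So $f=Xw$ for some $w=\sum w_kf_k$ in the same summand. Up to conjugation, this forces $w_1\ne0$ in the first case and $w_{n+1}\ne0$ in the second. For all larger even $k$, the vanishing of the $k$th component of $Xw$ gives
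\[
|w_{k+1}|^2(\lambda+k(k+1))=|w_{k-1}|^2(\lambda+k(k-1)).
\]
Hence $|w_k|^2\asymp1/k$ along odd $k$, which contradicts $w\in L^2$.

By \eqref{eigen}, the nonzero eigenvalues of $Q$ are therefore $2\kappa/\lambda_j$ for $j\ge1$, and $-2\kappa/(n(n-1))$ with multiplicity $d_n$ for even $n\ge2$.

\subsection{The mean}
We count loops by conjugacy class, in the spirit of \cite{SR}. A loop of length $t$ corresponds to a geodesic $\tilde v$ and an element $\eta\ne1$ with $\tilde v(s+t)=\eta\tilde v(s)$. Conjugate $\eta$ to $z\mapsto e^\ell z$, and let $\ell_0$ be its primitive length. The geodesics that occur are those with $y/x=e^u$ and $u>\ell$. Modulo the centralizer of $\eta$, their Liouville measure is $\ell_0\,du/\sinh^2(u/2)$.

The distance from such a geodesic to the axis has hyperbolic cosine $\coth(u/2)$. The formula for a Lambert quadrilateral then gives $\tanh(t/2)=\coth(u/2)\tanh(\ell/2)$. Changing variables from $u$ to $t$, we find
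\[
EN(T)=\int_0^T(T-t)q(t)\,dt,\qquad q(t)=\frac{\kappa}{2\cosh^2(t/2)}\sum_{\ell<t}\ell_0\coth\frac\ell2.
\]
The sum is over all oriented closed geodesics. The prime geodesic theorem \cite{Hej} states that $\sum_{\ell<t}\ell_0=e^t+O(e^{(1-c)t})$. Hence $q(t)=2\kappa+O(e^{-ct})$ and $\alpha_0=\int_0^\infty(q-2\kappa)\,dt$. Moreover,
\[
\int_0^Rq\,dt=\kappa\sum_{\ell<R}\ell_0\coth\frac\ell2\Big(\tanh\frac R2-\tanh\frac\ell2\Big)=2\kappa\sum_{\ell<R}\frac{\ell_0}{e^\ell-1}-2\kappa+o(1).
\]
By the prime geodesic theorem, the last sum minus $R$ has a limit. Since $\cZ'/\cZ(s)=\sum\ell_0e^{(1-s)\ell}/(e^\ell-1)$, Abel summation shows that this limit is $b_\U$. Thus $\alpha_0=2\kappa(b_\U-1)$, and \eqref{explicit} follows.

\subsection{The Laplace transform}
Put $u=s(1-s)$ and $M(u)=\log Ee^{u\Psi/4\kappa}$. By \eqref{explicit},
\[
2M'(u)=b_\U-1+\sum_{j\ge1}\Big(\frac1{\lambda_j-u}-\frac1{\lambda_j}\Big)+\sum_{n\text{ even}}d_n\Big(\frac1{n(1-n)-u}-\frac1{n(1-n)}\Big).
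\]
Let $\psi$ be the digamma function, $\lambda_0=0$, and $u_0=s_0(1-s_0)$. The resolvent form of the Selberg trace formula \cite{Hej} is
\[
\sum_{j\ge0}\Big(\frac1{\lambda_j-u}-\frac1{\lambda_j-u_0}\Big)=\Big[\frac{\cZ'(x)}{(2x-1)\cZ(x)}-(2g-2)\psi(x)\Big]_{x=s_0}^{x=s}.
\]
Letting $s_0\to1$, we find that the first sum in $2M'(u)$ equals
\[
\frac{\cZ'(s)}{(2s-1)\cZ(s)}-\frac1{s(s-1)}-(b_\U-1)-(2g-2)(\psi(s)-\psi(1)).
\]
By partial fractions, the second sum equals $(g-1)\big(\psi(1-\frac s2)+\psi(\frac{1+s}2)-\psi(1)-\psi(\frac12)\big)$. The duplication and reflection formulas for $\psi$ now give
\[
-2\frac{dM}{ds}=\frac{\cZ'(s)}{\cZ(s)}-\frac{2s-1}{s(s-1)}+\pi(g-1)(2s-1)\cot\frac{\pi s}2.
\]
Integration from $s=1$ yields \eqref{zeta}.

The poles and residues of the logarithmic derivative of $Ee^{z\Psi}$ determine the $\alpha_j$ with their multiplicities. The most negative one is $-\kappa$, and the positive ones then give the $\lambda_j$. Conversely, the spectrum determines $g$ and $\cZ$. \qed

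\section{The characteristic function away from $0$ and $\pi$}

\begin{proposition}\label{prop:minor}
Fix $B>0$ and $0<\beta<1/2$. Uniformly over functions $w$ on $S\U\times S\U$ with $\|w\|_{C^1}\le T^B$, and over $\theta$ with $\dist(\theta,\pi\Z)\ge T^{\beta-1}$, the expectation $E[w(v,\phi_Tv)e^{i\theta N(T)}]$ is negligible.
\end{proposition}

Throughout this section, $r=\log^2T$, $d=\lceil r\rceil$ and $\eps=r^{-4}$.

\subsection{A random walk}
Put $n=\lfloor T/10r\rfloor$. Consider a walk in $\tilde\U$ with geodesic steps $S_0,\dots,S_{3n}$, started at a uniform point of a fundamental domain. The directions of the steps are uniform. The last length is uniform on $[r,2T]$, and the other lengths are $r$ plus a variable with a fixed smooth density on $[0,1]$. All these choices are independent.

The lengths and turning angles form the \emph{shape} of the walk. Given the shape, any vector in a fixed position relative to the walk projects to $S\U$ with law $\mu$. In particular, let $D$ be the length of the \emph{chord} joining the ends of the walk, and let $v$ be its initial vector. Then $v$ has law $\mu$ and is independent of the shape.

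Put $f(t)=E[w(v,\phi_tv)e^{i\theta N(t)}]$. By Lemma~\ref{lem:return}, $f$ has Lipschitz constant $O(T^{B+1})$ near $T$. Let $0\le b\le1$ be a fixed bump function, rescaled to be supported in $[T,T+2T^{-B'}]$ and to equal $1$ on an interval of length $T^{-B'}$. As the last length runs from $r$ to $2T$, the length $D$ passes from below $T$ to above $T+1$, at speed at most $1$. So $Eb(D)\ge\frac12T^{-B'-1}$. Also
\[
E[b(D)f(D)]=\big(f(T)+O(T^{B+1-B'})\big)Eb(D).
\]
Since $B'$ is arbitrary, it suffices to show that $E[b(D)w(v,\phi_Dv)e^{i\theta N(D)}]$ is negligible.

Mark the two ends of the walk and the midpoints of the steps $S_{3j}$, $0<j<n$. Join consecutive marks by geodesic \emph{pieces} $\tau_0,\dots,\tau_{n-1}$. Say that the walk \emph{backtracks} if one of its interior angles is less than $e^{-r/10}$. This has negligible probability. If it does not backtrack, hyperbolic trigonometry shows that the marks lie, in order, within $O(e^{-cr})$ of the chord. The end vectors of the chord are then within $O(e^{-cr})$ of those of the walk. So $w$ may be replaced by a function of the first and last steps, and $D$ by $D'=\sum|\tau_j|$.

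We may also replace $N(D)$ by
\[
N'=\tfrac12\#\{(j,l,\eta):\eta\ne1,\ \tau_j\text{ crosses }\eta\tau_l\}.
\]
Indeed, move the marks to their projections on the chord. A crossing can appear or disappear only when an endpoint of one segment meets the other segment. This requires a projected mark to be within $O(e^{-cr})$ of another lift of the chord. By Lemma~\ref{lem:return}, applied conditionally on the shape, that has negligible probability. In the absence of backtracking, nonadjacent pieces contribute to $N'$ the crossing number $\mathsf i(\tau_j,\tau_l)$ of their projections to $\U$. We use this form of those terms.

We need two facts about a step other than the last, projected to $\U$.
\begin{itemize}
\item[(a)] Given one endpoint, the other has density $1+O(e^{-cr})$ with respect to normalized area.
\item[(b)] Given both endpoints, the direction at either one lies in an arc $I$ with probability $|I|/2\pi+O(e^{-cr})$.
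\end{itemize}
These are the usual estimates for lattice points in sectors \cite{Mar}. They follow by smoothing the two endpoints and the arc at scale $e^{-c'r}$ and applying \eqref{mix}. By (a), at negligible cost we may take the first $3n+1$ projected vertices to be independent and uniform. Given the vertices, the steps are independent.

Call an even $j$ with $0<j<n-1$ a \emph{site}. The piece $\tau_j$ is determined by the steps $S_{3j},\dots,S_{3j+3}$. Call $S_{3j+1},S_{3j+2}$ its \emph{free steps}, and call their common endpoint its \emph{middle vertex}. The data of distinct sites are independent and identically distributed. Divide the sites into two sets $\cA,\cB$, each of size at least $n/5$. Let $\cF$ be the $\sigma$-field generated by all projected steps other than the free ones, and by the middle vertices of the sites in $\cA$. Given $\cF$, the individual free steps of the sites in $\cA$ and the pieces $\tau_l$, $l\in\cB$, are all independent.

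The function $b$ has a Fourier transform of bounded $L^1$ norm. It therefore suffices to prove that
\begin{equation}\label{goal}
E\big|E[e^{i(\theta N'+xD')}\mid\cF]\big|^2\quad\text{is negligible, uniformly in }x\in\R.
\end{equation}

\subsection{Differencing}
Given $\cF$, the phase in \eqref{goal} is the sum of a function of the $\cA$-variables, a function of the $\cB$-variables, and $\theta\sum_{j\in\cA,l\in\cB}\mathsf i(\tau_j,\tau_l)$. For $l\in\cB$, let $\tau_l'$ be conditionally independent copies of $\tau_l$, and put
\[
h(\tau)=\sum_{l\in\cB}\big(\mathsf i(\tau,\tau_l)-\mathsf i(\tau,\tau'_l)\big).
\]
The Cauchy--Schwarz inequality removes the two one-sided functions, and with them $x$. It bounds \eqref{goal} by the expectation of $\prod_{j\in\cA}|E[e^{i\theta h(\tau_j)}\mid\cF,h]|$.

At a site in $\cA$, take two conditionally independent copies of each free step. Lift them with a common middle vertex. They lead to two initial marks $P,P'$ and two final marks $R,R'$. Form the signed sum of segments
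\[
\mathbf a=[P,R]+[P',R']-[P,R']-[P',R],
\]
and extend $\mathsf i$ and $h$ linearly. Two more applications of Cauchy--Schwarz bound the fourth power of the $j$th factor by the conditional mean of $\cos\theta h(\mathbf a)$. Now average over the sites in $\cA$, which are independent of each other and of $h$. The quantity \eqref{goal} is at most
\begin{equation}\label{weyl}
E(1-\Xi)^{|\cA|/4},\qquad\Xi=E\big[1-\cos\theta h(\mathbf a)\mid h\big]\in[0,1].
\end{equation}

\subsection{Test configurations}
Let $(\sigma,\sigma')$ have the law of $(\tau_l,\tau_l')$, and let $\mathbf e_k$ be the standard basis of $\Z^d$.

\begin{lemma}\label{lem:test}
There are a number $p_0\asymp\eps^4$ and sets $\mathcal T_1,\dots,\mathcal T_d$ of configurations, with $P(\mathbf a\in\mathcal T_k)\ge c\eps^6$, which have the following property. For any choice of $\mathbf a_k\in\mathcal T_k$, the vector $V=(\mathsf i(\mathbf a_k,\sigma)-\mathsf i(\mathbf a_k,\sigma'))_{k\le d}$ satisfies
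\[
P(V=0)\ge\tfrac12,\qquad P(V=2\mathbf e_k)\ge\tfrac12p_0\quad(1\le k\le d).
\]
\end{lemma}

\begin{proof}
Take unit vectors $v_1,\dots,v_d$, to be specified below, with base points $o_k$. Near $o_k$, measure angles from the parallel transport of $v_k$. Let $B_k$ be the ball of radius $4\eps$ about $o_k$.

Let $\mathcal T_k$ consist of the configurations without backtracking whose middle vertex is within $\eps/100$ of $o_k$, and whose steps towards $P,P',R,R'$ leave it at angles in
\[
\pi+[\eps,2\eps],\qquad\pi-[\eps,2\eps],\qquad[\eps,2\eps],\qquad-[\eps,2\eps],
\]
respectively. By (b), this set has probability at least $c\eps^6$.

Let $\mathcal S_k$ be the event that the middle vertex of $\sigma$ is within $\eps/100$ of $o_k$, and that its free steps leave this vertex at angles within $\eps/100$ of $\pi$ and $0$. By (b), $P(\mathcal S_k\mid\cF)=(1+o(1))p_0$ uniformly, for a number $p_0\asymp\eps^4$.

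Work in the Klein model centred at a lift of $o_k$, and lift $\mathbf a_k$ there. Its marks are within $O(e^{-2r})$ of the boundary circle. Its four segments meet the vertical diameter inside the lifted ball $B_k$. We make two observations.

First, on $\mathcal S_k$ and without backtracking, the lift of $\sigma$ through this ball has $P,R'$ on one side and $P',R$ on the other. It crosses $[P,R]$ and $[P',R']$, and does not cross the other two segments. So it contributes exactly $2$ to $\mathsf i(\mathbf a_k,\sigma)$.

Second, a lift of $\sigma$ which misses the ball, and whose endpoints are more than $8\eps$ from the four segments, almost surely contributes $0$. To see this, cut the four segments at the vertical diameter. The eight halves pair off, with opposite signs, as the long sides of four triangles whose bases lie in the ball. By convexity, each triangle lies within $8\eps$ of its long sides. The lift has its endpoints outside each triangle and misses its base. It therefore crosses the two long sides equally often.

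Call a piece \emph{clean} if it misses every $B_k$ and its endpoints are more than $8\eps$ from the projections of all the $\mathbf a_k$. Given its shape, $\sigma$ has a Liouville initial vector and length at most $4r$. So it is clean with probability $1-O(d\eps r)=1-o(1)$. When $\sigma$ and $\sigma'$ are both clean, $V=0$. This proves the first bound.

Let $\mathcal S_k^*$ be the part of $\mathcal S_k$, without backtracking, on which $\sigma$ meets $B_j$ for some $j\ne k$, or a second lift of $\sigma$ meets the lifted $B_k$. Choose the $v_k$ independently with law $\mu$. For a fixed walk, the vectors $v_k$ for which $\mathcal S_k$ occurs have measure $O(\eps^3)$. There are none unless the two free steps make an angle within $\eps$ of $\pi$, which is a condition on the shape of probability $O(\eps)$. Given the shape, a second lift passes within $C\eps$ of the point of $\sigma$ nearest the middle vertex with probability $O(\eps r)$, by Lemma~\ref{lem:return}. Each other ball is met with probability $O(\eps r)$. So the mean of $\sum_kP(\mathcal S_k^*)$ is $O(\eps^4d^2\eps r)=o(p_0)$. Fix $v_1,\dots,v_d$ for which this sum is $o(p_0)$.

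The pieces $\sigma,\sigma'$ are independent given $\cF$. Hence the event that $\mathcal S_k$ occurs and $\sigma'$ is clean has probability $(1+o(1))p_0$. Remove $\mathcal S_k^*$ and backtracking from this event. Since $\sigma$ and $\sigma'$ have the same endpoints in $\U$, our two observations give $V=2\mathbf e_k$ on what remains.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:minor}}
Fix $\mathbf a_k\in\mathcal T_k$. The vector $(h(\mathbf a_k))_k$ is a sum of $|\cB|$ independent copies of $V$. By Lemma~\ref{lem:test}, each copy can be generated so that, for each $k$, with probability $p_0$ it is a fair coin toss between $0$ and $2\mathbf e_k$. Put $n_*=\lfloor|\cB|p_0/2\rfloor$. Except with probability $de^{-cn_*}$, there are at least $n_*$ tosses of every type. Condition on everything except the outcomes of $n_*$ tosses of each type. The $h(\mathbf a_k)$ are then independent, and each is a constant plus twice a Binomial$(n_*,\frac12)$ variable.

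Put $\theta'=\dist(\theta,\pi\Z)$ and $m=\lceil3/(\theta'\sqrt{n_*})\rceil$. The conditional expectation of $e^{im\theta h(\mathbf a_k)}$ has modulus $|\cos m\theta|^{n_*}\le0.1$. Hence $1-\cos m\theta h(\mathbf a_k)\le0.1$ has conditional probability at most $0.6$. Put $y=0.1/m^2$, so that $y\ge c\min(1,n_*\theta'^2)$. Since $1-\cos mx\le m^2(1-\cos x)$, we obtain
\begin{equation}\label{anti}
P\big(1-\cos\theta h(\mathbf a_k)\le y\text{ for all }k\big)\le0.6^d+de^{-cn_*}.
\end{equation}

Now choose the $\mathbf a_k$ independently, from the law of $\mathbf a$ conditioned on $\mathcal T_k$. Suppose that $h$ satisfies $\Xi\le c'\eps^6y$, with $c'$ small. By Markov's inequality, the event in \eqref{anti} then has probability at least $0.99^d$ over this choice. By Fubini's theorem,
\[
P(\Xi\le c'\eps^6y)\le0.99^{-d}(0.6^d+de^{-cn_*}),
\]
which is negligible. Outside this event, the integrand of \eqref{weyl} is at most $\exp(-c|\cA|\eps^6y)$. Both $|\cA|$ and $n_*$ are at least $T(\log T)^{-C}$, and $\theta'\ge T^{\beta-1}$. So $|\cA|\eps^6y\ge T^\beta$ for large $T$. This proves \eqref{goal}. \qed

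\section{Proof of Theorem~\ref{thm:local}}

\subsection{Weights at the endpoints}
\begin{lemma}\label{lem:major}
Let $w$ be a smooth function on the square of a fixed finite connected cover of $S\U$. Suppose that each of its $C^k$ norms is bounded by a power of $T$, and that $E|w(v,\phi_Tv)|\le2$. Then, for $|\xi|\le T$,
\[
E[w(v,\phi_Tv)e^{i\xi W_T}]=\Big(\iint w\,d\mu\,d\mu\Big)Ee^{i\xi\Psi}+O\big((1+|\xi|)^3T^{-c}\big).
\]
\end{lemma}

\begin{proof}
Put $I=[\sqrt T,T-\sqrt T]$ and $W'=Y(I,I)/2T$. By \eqref{Y}, $\|W_T-W'\|_p\le C_pT^{-1/4}$ for every $p$. So $|W_T-W'|\le T^{-1/8}$ outside an event of negligible probability. We may thus replace $W_T$ by $W'$, with or without the weight.

Write the crossing count in $W'$ as a double sum of values of $H$, and replace $H$ by $H_m$ with $m=\lceil\log^2T\rceil$. By \eqref{Hm}, this changes it only with negligible probability. The resulting exponential, as a function of the state at the first or the last time of $I$, has $\|\cdot\|_s$ or $\|\cdot\|_u$ norm at most $T^C2^m$. Expand $w$ in products of eigenfunctions, and apply Lemma~\ref{lem:mix} across the two gaps of length $\sqrt T$. The expectation factors up to a negligible error, and \eqref{rate} finishes the proof.
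\end{proof}

\subsection{Closing the segment}
We detect closed geodesics by near returns, following Margulis \cite{Mar}. From now on $\eps=L^{-3}$ and $L/2\le T\le L+1$. Normalize Haar measure so that $\Gamma\backslash G$ has mass $1$. Let $\Theta$ be a probability density on $G$, smooth at scale $\eps$, and supported on matrices whose entries are within $\eps/10$ of those of $a_\eps$. Put
\[
w(u,u')=\sum_{\eta\in\Gamma}\Theta(u'^{-1}\eta u).
\]
Both partial integrals of $w$ equal $1$. By \eqref{mix}, $Ew(v,\phi_Tv)=1+O(e^{-cL})$.

If $w(v,\phi_Tv)\ne0$, lift $v$ to $G$. Then $v^{-1}\eta v=a_Th$ for a unique $\eta$ and some $h\in\operatorname{supp}\Theta$. The translation length $\ell$ of $\eta$ satisfies
\begin{equation}\label{trace}
2\cosh(\ell/2)=e^{T/2}h_{11}+e^{-T/2}h_{22}.
\end{equation}
So $T<\ell<T+2\eps$. The segment $\sigma=\tilde v([0,T])$ lies within $O(\eps)$ of the axis of $\eta$. Let $\gamma$ be the corresponding closed geodesic.

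\begin{lemma}\label{lem:close}
\textup{(i)} The measure $w(v,\phi_Tv)\,d\mu(v)\,dT$ assigns mass $(1+O(e^{-\ell}))\ell_0e^{-\ell}$ to the set of pairs $(v,T)$ associated with a given $\gamma$.

\textup{(ii)} For each $T$, outside an event of mass $O(\eps L)$ for $w(v,\phi_Tv)\,d\mu$, the geodesic $\gamma$ is primitive and $N(\gamma)=N(T)$.
\end{lemma}

\begin{proof}
(i) After unfolding, the mass is $\ell_0\int O(T,\ell)\,dT$, where $O(T,\ell)$ is the orbital integral of $\Theta(a_{-T}\,\cdot)$ at $a_\ell$. By Weyl's integration formula, a constant multiple of $\sinh^2(\ell/2)O(T,\ell)$ is the density at $\ell$ of the translation length of $a_Th$, when $h$ has density $\Theta$. For fixed $h$, \eqref{trace} gives $\partial\ell/\partial T=1+O(e^{-T})$. The mass is therefore $C_0\ell_0e^{-\ell}(1+O(e^{-\ell}))$, where $C_0$ depends only on $\U$. Summing over $\gamma$ and using the prime geodesic theorem gives $C_0=1$.

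(ii) Let the exceptional event be that $\tilde v(0)$ lies within $C\eps$ of $\eta'\sigma$ for some $\eta'\notin\langle\eta\rangle$. It contains the event that $\eta$ is not primitive. No nontrivial power of $\eta$ produces a crossing of $\sigma$, because $\sigma$ projects to an interval of length at most $T<\ell$ on the axis. Move $\sigma$ to a nearby fundamental segment of the axis. Off the exceptional event, no endpoint meets a translate by any $\eta'\notin\langle\eta\rangle$ during this motion. Hence $N(T)=N(\gamma)$.

Since $\tilde v(T)$ is within $O(\eps)$ of $\eta\tilde v(0)$, the exceptional event implies the event of Lemma~\ref{lem:return} at distance $O(\eps)$, either for $(s,I)=(0,[0,T/2])$ or for $(s,I)=(T,[T/2,T])$. Dominate the first event by a sum $F$ of $O(L)$ functions of the pairs $(v,\phi_{j\delta}v)$, $5\le j\le T/2\delta$, each smooth at scale $\eps$ and of mean $O(\eps)$. Expand $w$ in products and apply Lemma~\ref{lem:mix} between the times $T/2$ and $T$. As the partial integrals of $w$ equal $1$, we get $E[Fw]=EF+O(e^{-cL})=O(\eps L)$. The second event is symmetric.
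\end{proof}

\subsection{Parity}
Let $\mathsf H=H_1(S\U;\Z/2)$, let $z\in\mathsf H$ be the class of a fibre, and write $\vec\gamma$ for the class of the tangent lift of a curve $\gamma$. Johnson \cite{Joh} proved that $z\ne0$. He also proved that, for disjoint smooth simple closed curves $\gamma_1,\dots,\gamma_m$, the class $\sum\vec\gamma_i+mz$ depends only on the class of $\sum\gamma_i$ in $H_1(\U;\Z/2)$.

Perturb a primitive closed geodesic $\gamma$ so that its crossings are double points, and smooth each crossing compatibly with the orientation. This preserves $\vec\gamma$, and each smoothing changes the number of components by one. So $\vec\gamma+(N(\gamma)+1)z$ depends only on the class of $\gamma$ in $H_1(\U;\Z/2)$. Consequently there is a function $\mathsf s:\mathsf H\to\{\pm1\}$ with
\[
(-1)^{N(\gamma)}=\mathsf s(\vec\gamma),\qquad\mathsf s(\mathsf h+z)=-\mathsf s(\mathsf h).
\]

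Pass to the cover of $S\U$ with deck group $\mathsf H$. If $w(u,u')\ne0$, then for any lifts $\hat u,\hat u'$ there is a unique $\mathsf h\in\mathsf H$ with $\hat u'$ close to $\mathsf h\hat u$. Put $\hat w(\hat u,\hat u')=\mathsf s(\mathsf h)w(u,u')$. This function is smooth, and it has mean zero because $\sum_{\mathsf h}\mathsf s(\mathsf h)=0$. Off the exceptional event of Lemma~\ref{lem:close},
\[
(-1)^{N(T)}w(v,\phi_Tv)=\hat w(\hat v,\phi_T\hat v).
\]
Lemma~\ref{lem:major} therefore gives
\begin{equation}\label{parity}
E\big[w(v,\phi_Tv)e^{i(\pi+\xi/T)N(T)}\big]=O\big((1+|\xi|)^3T^{-c}\big),\qquad|\xi|\le T.
\end{equation}

\subsection{Fourier inversion}
We have
\[
E[w(v,\phi_Tv)\mathbf 1_{N(T)=n}]=\frac1{2\pi}\int_{-\pi/2}^{3\pi/2}e^{-in\theta}E[w(v,\phi_Tv)e^{i\theta N(T)}]\,d\theta.
\]
Choose $\beta>0$ small. Use Lemma~\ref{lem:major} for $|\theta|\le T^{\beta-1}$, the bound \eqref{parity} for $|\theta-\pi|\le T^{\beta-1}$, and Proposition~\ref{prop:minor} elsewhere. Since $Ee^{i\xi\Psi}$ decays rapidly, we obtain, uniformly in $n$,
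\begin{equation}\label{llt}
E[w(v,\phi_Tv)\mathbf 1_{N(T)=n}]=\frac1T\Big(\varrho\Big(\frac{n-\kappa T^2}T\Big)+O(T^{-c})\Big).
\end{equation}

Multiply \eqref{llt} by $e^T/T$ and integrate over $[L/2,L]$. By Lemma~\ref{lem:close}, the left side counts the primitive closed geodesics with $\ell(\gamma)\le L$ and $N(\gamma)=n$, up to an error $O(\eps e^L)=O(e^L/L^3)$. This error includes the exceptional events, the lengths within $2\eps$ of $L/2$ or $L$, and the geodesics shorter than $L/2$. The count is thus
\[
\int_{L/2}^L\frac{e^T}{T^2}\,\varrho\Big(\frac{n-\kappa T^2}T\Big)dT+O\Big(\frac{e^L}{L^{2+c}}\Big).
\]
Put $T=L-s$ and $y=(n-\kappa L^2)/L$. The argument of $\varrho$ is $(L/T)(y+2\kappa s-\kappa s^2/L)$. Since $\varrho$ is a Schwartz function, the integral equals $e^LL^{-2}(\varrho^*(y)+O(1/L))$, uniformly in $y$. \qed

\begin{thebibliography}{99}
\bibitem{BG} V. Bentkus and F. G\"otze, Lattice point problems and distribution of values of quadratic forms, \emph{Ann. of Math.} 150 (1999).
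\bibitem{Bon} F. Bonahon, The geometry of Teichm\"uller space via geodesic currents, \emph{Invent. Math.} 92 (1988).
\bibitem{CL} M. Chas and S. P. Lalley, Self-intersections in combinatorial topology: statistical structure, \emph{Invent. Math.} 188 (2012); arXiv:1012.0580.
\bibitem{Cz} B. Czech, L. Lamprou, S. McCandlish, B. Mosk and J. Sully, A stereoscopic look into the bulk, \emph{J. High Energy Phys.} (2016).
\bibitem{Dol} D. Dolgopyat, On decay of correlations in Anosov flows, \emph{Ann. of Math.} 147 (1998).
\bibitem{ES} V. Erlandsson and J. Souto, \emph{Mirzakhani's Curve Counting and Geodesic Currents}, Birkh\"auser, 2022.
\bibitem{GGP} I. M. Gelfand, M. I. Graev and I. I. Piatetski-Shapiro, \emph{Representation Theory and Automorphic Functions}, Saunders, 1969.
\bibitem{Gui} C. Guillarmou, Invariant distributions and X-ray transform for Anosov flows, \emph{J. Differential Geom.} 105 (2017).
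\bibitem{GK} V. Guillemin and D. Kazhdan, Some inverse spectral results for negatively curved 2-manifolds, \emph{Topology} 19 (1980).
\bibitem{Hej} D. A. Hejhal, \emph{The Selberg Trace Formula for $\mathrm{PSL}(2,\R)$, Vol.~I}, Lecture Notes in Math. 548, Springer, 1976.
\bibitem{HK} S. Hurder and A. Katok, Differentiability, rigidity and Godbillon--Vey classes for Anosov flows, \emph{Publ. Math. IH\'ES} 72 (1990).
\bibitem{Joh} D. Johnson, Spin structures and quadratic forms on surfaces, \emph{J. London Math. Soc.} 22 (1980).
\bibitem{Lal} S. P. Lalley, Statistical regularities of self-intersection counts for geodesics on negatively curved surfaces, \emph{Duke Math. J.} 163 (2014), 1191--1261; arXiv:1111.2060.
\bibitem{Liv} C. Liverani, On contact Anosov flows, \emph{Ann. of Math.} 159 (2004).
\bibitem{Mar} G. A. Margulis, \emph{On Some Aspects of the Theory of Anosov Systems}, Springer, 2004.
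\bibitem{Mir} M. Mirzakhani, Growth of the number of simple closed geodesics on hyperbolic surfaces, \emph{Ann. of Math.} 168 (2008).
\bibitem{Ota} J.-P. Otal, Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative, \emph{Ann. of Math.} 131 (1990).
\bibitem{Par} H. Parlier, Counting curves with bounded intersection, arXiv:2610.32723.
\bibitem{SR} M. Sieber and K. Richter, Correlations between periodic orbits and their r\^ole in spectral statistics, \emph{Phys. Scripta} T90 (2001).
\bibitem{Tor} T. Torkaman, Entropy and self-intersection number of geodesic currents on compact hyperbolic surfaces, arXiv:2604.05174.
\bibitem{Wro} M. Wroten, \emph{The Eventual Gaussian Distribution of Self-Intersection Numbers on Closed Surfaces}, Ph.D. thesis, Stony Brook University, 2013.
\end{thebibliography}

\end{document}
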